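\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\O{\mathcal O}
\def\M{\mathcal M}
\def\cP{\mathcal P}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cA{\mathcal A}
\def\cZ{\mathcal Z}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\fH{\mathfrak H}
\def\eps{\varepsilon}
\def\curl{\operatorname{curl}}
\def\div{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\Ker{\operatorname{Ker}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The periodic Maxwell system at high frequencies]{The periodic Maxwell system in a bounded domain at high frequencies: uniform estimates and boundary control}
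\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A resonator $\O\subset\R^3$ of class $C^{1,1}$ is filled with a medium of period $\eps$, whose permittivity and permeability are merely bounded and positive definite. We prove that a field of real frequency $\omega$ is bounded in $L_2$ by its sources and its tangential boundary values, uniformly in $\eps$ and $\omega$, as long as $\eps\omega$ stays below the first threshold of the Bloch spectrum. The estimate fails at every simple threshold. It follows that all modes with $\omega\le c/\eps$ can be observed and controlled from the boundary, uniformly in $\eps$. The same holds for acoustics and elasticity in any dimension $d\ge2$. This solves the problem of J.-L.~Lions on uniform boundary controllability in a frequency range of optimal order; the range known before was $\omega\le C\eps^{-1/3}$. For acoustics we also allow observation on any part of the boundary satisfying the geometric control condition, and, for H\"older coefficients, we prove the reverse inequality.
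\end{abstract}

\maketitle

\section*{Introduction}

This paper belongs to the homogenization theory of periodic differential operators; see \cite{ZhKO,BSu} for the background.

\subsection{Homogenization at a fixed frequency}
For a periodic function $f$, put $f^\eps(x)=f(x/\eps)$. Let $\M_\eps$ be the Maxwell operator of a perfectly conducting resonator $\O$ with permittivity $\eta^\eps$ and permeability $\mu^\eps$. Suslina \cite{Su} approximated $(\M_\eps-i)^{-1}$ in the operator norm, in terms of the effective operator, with error $O(\sqrt\eps)$. She assumed only that $\partial\O\in C^{1,1}$ and that $\eta,\mu$ are bounded and positive definite.

A result of this kind describes a bounded part of the spectrum. However, one expects the medium to transmit waves as a homogeneous one does until the wavelength is comparable with the period. This concerns about $\eps^{-3}$ modes, with frequencies $\omega\le c/\eps$. They cannot be reached by comparison with the effective solution. The true and the effective dispersion laws differ by terms of order $\eps\omega^2$ or $\eps^2\omega^3$ (cf.\ \cite{DSu}), so for $\omega\gg\eps^{-2/3}$ the two waves are in general out of phase before they cross $\O$.

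\subsection{The problem of Lions}
A precise form of this expectation goes back to J.-L.~Lions \cite{Li}. Let $u$ solve $\rho^\eps u_{tt}=\div g^\eps\nabla u$ in $\O$ with the Dirichlet condition, and let $\mathcal E(u)$ be its energy. He asked whether such waves are controllable from the boundary uniformly in $\eps$. The question leads to the inequalities
\begin{equation}\label{lions}
c\,\mathcal E(u)\le\int_0^T\!\!\int_{\partial\O}|\nabla u|^2\,dS\,dt\le C\,\mathcal E(u)
\end{equation}
with $c,C,T$ independent of $\eps$. The first one is called observability and is dual to controllability.

Avellaneda, Bardos and Rauch \cite{ABR} showed that frequencies of order $1/\eps$ destroy uniform controllability, so high frequencies must be cut off. For $d=1$, Castro and Zuazua \cite{CZ} proved that a cut-off at $c/\eps$ suffices. For $d\ge2$, Lebeau \cite{Le} reached this range for a smooth oscillating density, but with observation in an open subset of the domain. For observation on the boundary, Lin and Shen \cite{LS} proved \eqref{lions} for $\omega\le C\eps^{-1/3}$, with Lipschitz coefficients. For a single eigenfunction, Kenig, Lin and Shen \cite{KLS} obtained the two-sided bound for $\omega\le c\eps^{-1/2}$. To our knowledge, these are the best results for $d\ge2$, and none is available for the periodic Maxwell system.

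A related question is whether a resonator with absorbing walls satisfies a resolvent bound that is uniform in the real frequency. Such bounds for heterogeneous media are usually derived from monotonicity of the coefficients along rays (see, e.g., \cite{CMS}), which excludes periodic media.

\subsection{Main results}
Let $\lambda_*>0$ be the first threshold of the Bloch spectrum of the medium of period one. Roughly speaking, it is the lowest frequency of a standing Bloch wave. Fix $\lambda_0<\lambda_*$. We prove that for $1\le\omega\le\lambda_0/\eps$ and all fields $u,v$,
\begin{equation}\label{intro}
\begin{aligned}
\|u\|_{L_2(\O)}+\|v\|_{L_2(\O)}\le C\big(&\|\curl v+i\omega\eta^\eps u\|_{L_2(\O)}+\|\curl u-i\omega\mu^\eps v\|_{L_2(\O)}\\
&+\|n\times u\|_{L_2(\partial\O)}+\|n\times v\|_{L_2(\partial\O)}\big),
\end{aligned}
\end{equation}
where $C$ depends neither on $\eps$ nor on $\omega$. No boundary condition is imposed, and the assumptions on $\O,\eta,\mu$ are those of \cite{Su}. If the threshold $\lambda_*$ is simple, then \eqref{intro} fails at $\eps\omega=\lambda_*$. For smooth isotropic media with a cubic lattice, \eqref{intro} holds for all values of $\eps\omega$ outside a discrete set.

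From \eqref{intro} we deduce uniform observability and controllability of all modes with $\omega\le\lambda_0/\eps$, and the uniform resolvent bound for absorbing walls. The analog of \eqref{intro} and observability are also proved for second order systems. For acoustics and $\omega\le c/\eps$ we prove both inequalities \eqref{lions}, the second one for H\"older coefficients. In the first one, $\partial\O$ may be replaced by any subset satisfying the geometric control condition of the effective medium.

\subsection{Method}
Measure lengths in wavelengths. A field extended by zero solves a periodic equation in the whole space, with a source near the boundary. We combine two estimates for this equation.

The first is a Rellich identity in which derivatives are replaced by lattice translations. Translations commute with the coefficients, so no smoothness is needed and no phase error arises. The identity bounds the energy by the product of the source and the field in a boundary layer a few wavelengths thick. Translations were used for static Rellich estimates by Kenig and Shen \cite{KS}, and our multiplier is a finite range version of the conjugate operators of G\'erard and Nier \cite{GN}.

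The second estimate bounds the field in that layer by the source. It uses the vanishing of the field on one side of the boundary. We prove it by passing to complex quasimomenta and averaging over circles that avoid the poles, as Malgrange \cite{Ma} did for constant coefficients.

For a part of the boundary we use escape functions in the spirit of \cite{MRS}, again realized by lattice translations. The passage from stationary estimates to observability is the standard one of \cite{BZ,Mi}.

\subsection{Plan of the paper}
Section 1 contains preliminaries and Section 2 the statements. Sections 3 and 4 treat the operator on the cell and in $\R^d$. The stationary estimates are proved in Sections 5 and 6, the nonstationary ones in Section 7. Section 8 deals with thresholds and sharpness.

\subsection{Notation}
We write $D=-i\nabla$, and $\|\cdot\|$, $(\cdot,\cdot)$ for the norm and the inner product in $L_2$. The dot product is bilinear. The outer normal is $n$ and the surface measure is $dS$. If a trace does not belong to $L_2$, its $L_2$-norm is $+\infty$. Constants never depend on $\eps$, $\omega$, or the solution.

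\section{Preliminaries}

\subsection{The class of operators}\label{class}
Let $d\ge2$. The lattice of periods is $\Z^d$; any other lattice reduces to it by a linear change of variables. A matrix-valued function $a$ is called a \emph{coefficient} if it is periodic, Hermitian and positive, and $a,a^{-1}\in L_\infty$. Let $b(\xi)=\sum_j\xi_jb_j$, where the $b_j$ are Hermitian $(N\times N)$-matrices. We assume that the rank of $b(\xi)$ is a positive constant on $\R^d\setminus\{0\}$. We study the operator $b(D)-\omega a^\eps$, with two examples in mind.

\emph{The Maxwell system.} Here $d=3$, $U=(u,v)$ is the pair of electric and magnetic intensities, $\eta,\mu$ are real coefficients, and
\[
b(D)U=(i\curl v,\,-i\curl u),\qquad a=\operatorname{diag}(\eta,\mu).
\]

\emph{Second order systems.} Let $A_\eps=\beta(D)^*g^\eps\beta(D)$, where $\beta(\xi)=\sum_j\xi_j\beta_j$ is injective for $\xi\in\R^d\setminus\{0\}$, and let $g,\rho$ be coefficients. This class \cite{BSu} contains acoustics and elasticity. The equation $A_\eps u=\omega^2\rho^\eps u$ corresponds to
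\[
b(\xi)=\begin{pmatrix}0&\beta(\xi)^*\\ \beta(\xi)&0\end{pmatrix},\qquad a=\operatorname{diag}(\rho,g^{-1}),\qquad U=(\omega u,\,g^\eps\beta(D)u).
\]

\subsection{Thresholds}
Let $\fH=L_2(\R^d/\Z^d;\C^N)$ and $\mathcal D=\{V\in\fH:b(D)V\in\fH\}$. On $\mathcal D$ consider
\[
\cH(k,\lambda)=b(D+k)-\lambda a,\qquad k\in\C^d,\ \lambda>0.
\]
Put $\cN(k,\lambda)=\Ker\cH(k,\lambda)$ and $\Phi_\lambda=\{k\in\R^d:\cN(k,\lambda)\ne\{0\}\}$.

\begin{definition}
A number $\lambda>0$ is a \emph{threshold} if, for some $k\in\Phi_\lambda$, none of the forms $(b(X)V,V)$, $X\in\R^d$, is positive definite on $\cN(k,\lambda)$. It is \emph{simple} if this happens with $\dim\cN(k,\lambda)=1$. The infimum of the thresholds is denoted by $\lambda_*$.

A number $\lambda>0$ is \emph{regular} if it is not a threshold and $\Phi_\lambda$ contains no straight line. A compact set $I\subset[0,\infty)$ is \emph{admissible} if all its nonzero points are regular.
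\end{definition}

For the Maxwell system, $(b(X)V,V)=2X\cdot\int\Re(u\times\overline v)$ is the mean energy flux in the direction $X$. A simple threshold is a critical value of a simple band function.

\subsection{The domain}
The following condition is assumed throughout.

\begin{condition}\label{dom}
$\O$ is a bounded Lipschitz domain which is the intersection of finitely many bounded $C^{1,1}$ domains.
\end{condition}

All bounded $C^{1,1}$ domains and all bounded convex polyhedra qualify. Fix $\omega_0>0$. For $\omega\ge\omega_0$ put
\[
\Omega=\omega\O,\qquad \Sigma_K=\{y\in\R^d:\dist(y,\partial\Omega)<K\}.
\]
The domains $\Omega$ are uniformly Lipschitz. Hence
\begin{equation}\label{trace}
\|\varphi\,dS\|_{H^{-3/4}(\R^d)}\le C\|\varphi\|_{L_2(\partial\Omega)}.
\end{equation}
Moreover, for a fixed $r_1>0$ the layer $\Sigma_{r_1}$ is covered by charts $\cC$ such that the sets $3\cC$ lie in $\Sigma_1$ and have bounded overlap. Here $s\cC=\{|y'|<sc,\ |y_d-\varphi(y')|<sc\}$ in suitable coordinates, $c$ is fixed, and $\Omega\cap3\cC$ is the part of $3\cC$ above the Lipschitz graph of $\varphi$.

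\subsection{Known results}
Let $g$ be a real $(d\times d)$-coefficient with effective matrix $g^0$. The following facts hold uniformly in $\lambda>0$ and under translations of $g$.

(K1) \emph{The Meyers estimate} \cite{Me}. For every sufficiently small $\sigma>0$, an $H^1$-solution of $\div g^\lambda\nabla\phi=\div f_1+f_0$ in $\Omega\cap2\cC$ that vanishes on $\partial\Omega\cap2\cC$ satisfies
\[
\|\nabla\phi\|_{L_{2+\sigma}(\Omega\cap\cC)}\le C\big(\|\nabla\phi\|_{L_2}+\|f_1\|_{L_{2+\sigma}}+\|f_0\|_{L_2}\big),
\]
with the norms on the right taken over $\Omega\cap2\cC$. This follows from the analogous interior estimate by flattening and odd reflection.

(K2) \emph{Convergence of fluxes} \cite[Chapters 1, 5]{ZhKO}. Let $\lambda_j\to0$, let $u_j\rightharpoonup w$ in $H^1(B)$, and let $\div g^{\lambda_j}\nabla u_j$ be bounded in $L_2(B)$. Then $g^{\lambda_j}\nabla u_j\rightharpoonup g^0\nabla w$ in $L_2(B)$. If also $\phi_j\rightharpoonup\phi$ in $H^1(B)$, then $g^{\lambda_j}\nabla u_j\cdot\nabla\phi_j\to g^0\nabla w\cdot\nabla\phi$ in distributions.

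(K3) \emph{The estimates of Avellaneda and Lin} \cite{AL}. Let $g$ be H\"older continuous and let $G$ be a bounded $C^{1,1}$ domain. Then $\|\nabla w\|_{L_2(\partial G)}\le C\|\div g^\lambda\nabla w\|_{L_2(G)}$ for $w\in H^1_0(G)$; this is dual to their estimate for the $L_2$ Dirichlet problem. If instead $\div g^\lambda\nabla w=0$ in $G$ and $w=0$ on $\partial G\cap B(y,2r)$, then $|\nabla w|\le C_r\|w\|_{H^1(G)}$ in $G\cap B(y,r)$. The constants depend on $G$ only through its $C^{1,1}$ character.

\section{Statement of the problem. Main results}

\subsection{The range of frequencies}

\begin{proposition}\label{thr}
$1^\circ$. The thresholds have no finite accumulation point. In particular, $\lambda_*>0$.

$2^\circ$. The regular values form an open set containing $(0,\lambda_*)$. Thus $[0,\lambda_0]$ is admissible for every $\lambda_0<\lambda_*$.

$3^\circ$. For the Maxwell system with scalar $\Z^3$-periodic $\eta,\mu\in C^2$, every $\lambda>0$ that is not a threshold is regular.
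\end{proposition}

\subsection{The Maxwell system}
Our main result is the following. We write $n\times U=(n\times u,n\times v)$.

\begin{theorem}\label{main}
Let $I$ be admissible and $\omega_0>0$. There is a constant $C$ such that for $\omega\ge\omega_0$, $\eps\omega\in I$, and all $U\in L_2(\O;\C^6)$ with $b(D)U\in L_2(\O;\C^6)$,
\begin{equation}\label{mainest}
\|U\|_{L_2(\O)}\le C\big(\|(b(D)-\omega a^\eps)U\|_{L_2(\O)}+\|n\times U\|_{L_2(\partial\O)}\big).
\end{equation}
The constant depends only on $\eta,\mu,I,\omega_0$ and $\O$.
\end{theorem}

\begin{corollary}\label{imp}
Suppose in addition that $n\times U\in L_2(\partial\O)$ and that $U$ satisfies the absorbing condition $n\times u=\vartheta\,(n\times v)\times n$ with a constant $\vartheta>0$. Then $\|U\|\le C_\vartheta\|(b(D)-\omega a^\eps)U\|$.
\end{corollary}

Let $\M_\eps=(a^\eps)^{-1}b(D)$ with the boundary condition $n\times u=0$. This operator is selfadjoint in $L_2(\O)$ with the weight $a^\eps$. On the orthogonal complement of its kernel it has a compact inverse \cite{BS}. Up to the kernel, it is the operator of \cite{Su} written in terms of intensities. Let $\fH_\eps(I)$ be the span of the eigenfields with eigenvalues $\omega\ne0$ such that $\eps|\omega|\in I$.

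\begin{theorem}\label{obs}
Let $I$ be admissible. There are $T$ and $C$ such that the following holds for all $0<\eps\le1$.

$1^\circ$. If $U^0\in\fH_\eps(I)$ and $(u(t),v(t))=e^{-it\M_\eps}U^0$, then
\begin{equation}\label{obsest}
\|U^0\|^2\le C\int_0^T\|n\times v(t)\|^2_{L_2(\partial\O)}\,dt.
\end{equation}

$2^\circ$. For every $U^0\in L_2(\O;\C^6)$ there is $\psi\in C_0^\infty((0,T)\times\R^3;\C^3)$ such that $\|n\times\psi\|_{L_2((0,T)\times\partial\O)}\le C\|U^0\|$ and the solution of
\[
\eta^\eps u_t=\curl v,\quad\mu^\eps v_t=-\curl u,\quad n\times u|_{\partial\O}=n\times\psi,\quad U(0)=U^0
\]
is orthogonal to $\fH_\eps(I)$, with the weight $a^\eps$, at time $T$.
\end{theorem}

\begin{proposition}\label{sharp}
Let $\lambda$ be a simple threshold. For $\eps\omega=\lambda$ and small $\eps$, the best constant in \eqref{mainest} is at least $c/\eps$. If $\eta,\mu,\partial\O$ are smooth and $\lambda$ is an interior point of a compact set $I$, then \eqref{obsest} fails for small $\eps$, whatever $T$ and $C$ are.
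\end{proposition}

\subsection{Second order systems}
For $u\in H_0^1(\O)$ with $A_\eps u\in L_2(\O)$, let $\partial_\nu u=i\beta(n)^*g^\eps\beta(D)u$ be the conormal derivative, defined by Green's formula. Let $\fH^D_\eps(I)$ be the span of the Dirichlet eigenfunctions $A_\eps u=\omega^2\rho^\eps u$ with $\omega>0$, $\eps\omega\in I$. An \emph{$I$-wave} is a solution of $\rho^\eps u_{tt}+A_\eps u=0$ with values in $\fH_\eps^D(I)$. Its energy is $\mathcal E(u)=(\rho^\eps u_t,u_t)+(A_\eps u,u)$.

\begin{theorem}\label{second}
Let $I$ be admissible. For $\omega\ge\omega_0$, $\eps\omega\in I$, and $u\in H_0^1(\O)$ with $A_\eps u\in L_2(\O)$,
\begin{equation}\label{secest}
\omega\|u\|+\|\nabla u\|\le C\big(\|(A_\eps-\omega^2\rho^\eps)u\|+\|\partial_\nu u\|_{L_2(\partial\O)}\big).
\end{equation}
There are $T,C$ such that $\mathcal E(u)\le C\int_0^T\|\partial_\nu u\|^2_{L_2(\partial\O)}dt$ for all $I$-waves and all $0<\eps\le1$.
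\end{theorem}

\subsection{The acoustics operator}\label{ac}
Now let $A_\eps=-\div g^\eps\nabla$ with real $g$, and let $\partial\O\in C^{1,1}$. After a linear change of variables and division by a constant, $g^0$ is the identity matrix and $\rho$ has mean value one. In these coordinates, a \emph{ray} is a Lipschitz curve $x:\R\to\overline\O$ such that $|\dot x|=1$ a.e.\ and
\[
\ddot x=-n(x)\,\mathfrak m,
\]
where $\mathfrak m\ge0$ is a Radon measure supported in $\{t:x(t)\in\partial\O\}$. This includes reflected and gliding motion. A nonempty open set $\Gamma\subset\partial\O$ satisfies the \emph{geometric control condition} if for every ray there is $t\in\operatorname{supp}\mathfrak m$ with $x(t)\in\Gamma$. This is the form in which we use the condition of Bardos, Lebeau and Rauch \cite{BLR}.

An example is the set $\Gamma=\{x:(x-x_0)\cdot n(x)>0\}$ used by Lions. Indeed, on a ray violating the condition, the bounded function $(x-x_0)\cdot\dot x$ would have derivative at least $1$.

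\begin{theorem}\label{gcc}
Let $\Gamma$ satisfy the geometric control condition. There are $\lambda_0,T,C>0$ such that for $0<\eps\le1$ every $[0,\lambda_0]$-wave satisfies
\[
\mathcal E(u)\le C\int_0^T\|\partial_\nu u\|^2_{L_2(\Gamma)}\,dt.
\]
If $g$ is H\"older continuous, then also $\int_0^T\|\nabla u\|^2_{L_2(\partial\O)}dt\le C\mathcal E(u)$. In this case the normalized eigenfunctions with $\omega\le\lambda_0/\eps$ satisfy $c\omega^2\le\int_{\partial\O}|\nabla u|^2dS\le C\omega^2$.
\end{theorem}

\begin{remark}
{\rm 1)} We do not determine the least possible $T$. In Theorem \ref{gcc}, $\lambda_0$ may be smaller than $\lambda_*$.

{\rm 2)} A threshold that is not simple need not be an obstruction, as a homogeneous medium shows.
\end{remark}

\section{The study of the operator on the cell}

\subsection{Invertibility}
Put
\[
S(\zeta,\lambda)=\lambda^{-1}\cH(\lambda\zeta,\lambda)=\lambda^{-1}b(D)+b(\zeta)-a,\qquad \mathcal B_\lambda=[-\pi/\lambda,\pi/\lambda]^d.
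\]
A shift of $\zeta$ by a vector of $2\pi\lambda^{-1}\Z^d$ gives a unitarily equivalent operator. Let $P(\xi)$ be the orthogonal projection onto $\Ker b(\xi)$. It is smooth for $\xi\ne0$. Differentiating $b(\xi)P(\xi)=0$ gives the first of the relations
\begin{equation}\label{rank}
P(\xi)b(\zeta)P(\xi)=0\quad(\zeta\in\C^d),\qquad |b(\xi)w|\ge c|\xi||w|\quad(w\perp\Ker b(\xi)),
\end{equation}
and the second follows by homogeneity. Let $P$ be the projection in $\fH$ that acts as $P(m)$ on the Fourier mode $e^{2\pi im\cdot x}$, $m\ne0$, and annihilates constants. Then
\[
Pb(\zeta)P=0,\qquad \Ker b(D)=\C^N\oplus P\fH,\qquad\mathcal D=P\fH\oplus(1-P)H^1.
\]
Let $\Pi$ be the orthogonal projection onto $\Ker b(D)$, and let $a^0>0$ be the Schur complement of $PaP$ in $\Pi a\Pi$. This is the effective matrix; for the Maxwell system, $a^0=\operatorname{diag}(\eta^0,\mu^0)$.

\begin{lemma}\label{block}
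Let $B$ be selfadjoint, let $Q$ be the orthogonal projection onto $\Ker B$, and let $\|Bw\|\ge M\|w\|$ for $w\perp\Ker B$. Suppose that $\|W\|\le C_1$ and that $QWQ$ has an inverse on $\Ker B$ of norm at most $C_1$. If $M\ge M_0(C_1)$, then $\|(B+W)^{-1}\|\le C(C_1)$.
\end{lemma}

\begin{proof}
The Schur complement of $QWQ$ in $B+W$ differs from the restriction of $B$ to $(\Ker B)^\perp$ by an operator of norm at most $C_1+C_1^3$.
\end{proof}

\begin{lemma}\label{inv}
$1^\circ$. $S(\zeta,\lambda):\mathcal D\to\fH$ is Fredholm of index zero.

$2^\circ$. There is $R_0$ such that $\|S(\zeta,\lambda)^{-1}\|\le C$ whenever $\lambda>0$, $\xi\in\mathcal B_\lambda$, $|\xi|\ge R_0$ and $|\zeta-\xi|\le2$.

$3^\circ$. The polynomial $\det(b(\zeta)-a^0)$ does not vanish for large real $\zeta$. On any compact subset of $\C^d$ where it does not vanish, $\|S(\zeta,\lambda)^{-1}\|\le C$ for all small $\lambda$.
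\end{lemma}

\begin{proof}
$1^\circ$. The projection $1-P$ is compact from $\mathcal D$ to $\fH$. So, up to a compact operator, $S$ is block triangular with the invertible diagonal blocks $-PaP$ and $\lambda^{-1}b(D)+i$.

$2^\circ$. Apply Lemma \ref{block} to $B=b(\lambda^{-1}D+\xi)$ and $W=b(\zeta-\xi)-a$. Since $|\xi+2\pi m/\lambda|\ge|\xi|$ for $m\in\Z^d$, \eqref{rank} gives $M=c|\xi|$ and $QWQ=-QaQ$.

$3^\circ$. The first claim follows in the same way with $B=b(\zeta)$ and $W=-a^0$ in $\C^N$. For the second, take $B=\lambda^{-1}b(D)$ and $W=b(\zeta)-a$. Then $Q=\Pi$, $M=c/\lambda$, and the Schur complement of $-PaP$ in $\Pi W\Pi$ is $b(\zeta)-a^0$.
\end{proof}

\subsection{Circles without poles}

\begin{lemma}\label{circ}
Let $I$ be admissible and $0<\delta\le1$. There are a finite set $\mathcal R\subset(0,\delta]$ and a constant $C$ with the following property. For every $\lambda\in I\setminus\{0\}$, $\xi\in\R^d$ and unit vector $e\in\R^d$, there is $r\in\mathcal R$ such that
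\[
\|S(\xi+(z-i\delta)e,\lambda)^{-1}\|\le C\qquad\text{for all }z\in\C,\ |z|=r.
\]
\end{lemma}

\begin{proof}
We may assume that $\xi\in\mathcal B_\lambda$. If $|\xi|\ge R_0$, any $r\le\delta$ will do. The remaining triples $(\xi,e,\lambda)$ lie in the compact set $\{|\xi|\le R_0\}\times\mathbb S^{d-1}\times I$. Consider a point of this set.

If $\lambda>0$, the holomorphic Fredholm family $z\mapsto S(\xi+ze,\lambda)$ is invertible at some real $z$, since $\Phi_\lambda$ contains no line. Hence it is invertible outside a discrete set. If $\lambda=0$, the polynomial $z\mapsto\det(b(\xi+ze)-a^0)$ has finitely many zeros. In both cases some circle of radius $r\le\delta$ about $-i\delta$ misses the exceptional set. The required bound then holds with this $r$ for all nearby triples: by bounded perturbation of $\cH$ in the first case, and by Lemma \ref{inv}($3^\circ$) in the second. It remains to take a finite subcover.
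\end{proof}

\subsection{The multiplier}
We look for a function $X:\R^d\to\R^d$ such that
\begin{equation}\label{mourre}
\|V\|^2\le(b(X(\xi))V,V)+C\|S(\xi,\lambda)V\|^2,\qquad\xi\in\R^d,\ V\in\mathcal D.
\end{equation}

\begin{lemma}\label{mult}
$1^\circ$. Suppose that $\lambda'>0$ is not a threshold. There is a real $2\pi\Z^d$-periodic trigonometric polynomial $Y$ such that \eqref{mourre} holds with $X(\xi)=Y(\lambda\xi)$, uniformly for $\lambda$ near $\lambda'$.

$2^\circ$. There are $\lambda_1,r_0,M>0$ such that \eqref{mourre} holds uniformly for $0<\lambda\le\lambda_1$, with $X_j(\xi)=Mr^{-1}\sin r\xi_j$ and some $r\in\lambda\Z\cap[r_0/2,r_0]$.
\end{lemma}

\begin{proof}
$1^\circ$. Given $k'\in\R^d$, choose $X'$ with $(b(X')V,V)\ge4\|V\|^2$ on $\cN(k',\lambda')$. The distance from any $V\in\mathcal D$ to this space is at most $C\|\cH(k',\lambda')V\|$. Hence
\[
3\|V\|^2\le(b(X')V,V)+C\|\cH(k',\lambda')V\|^2.
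\]
With $2$ in place of $3$ and a larger $C$, this persists for $(k,\lambda)$ near $(k',\lambda')$. The inequality is affine in $X'$, so we can glue these vectors by a periodic partition of unity in $k$. Uniform approximation by a trigonometric polynomial gives $Y$.

$2^\circ$. By periodicity, let $\xi\in\mathcal B_\lambda$. For $|\xi|\ge R_0$ use Lemma \ref{inv}($2^\circ$). Let $|\xi|\le R_0$. We have
\[
(b(\xi)V,V)=(aV,V)+(SV,V)-\lambda^{-1}(b(D)V,V).
\]
The nonzero spectrum of $b(D)$ is separated from zero, so
\[
|(b(D)V,V)|\le C\|b(D)V\|^2\le C\lambda^2(\|SV\|^2+\|V\|^2).
\]
Thus $(b(\xi)V,V)\ge c\|V\|^2-C\|SV\|^2$ for small $\lambda$. Since $|X(\xi)/M-\xi|\le r_0^2R_0^3$, it suffices to take $r_0$ small, $\lambda_1\le r_0/2$ small, and $M$ large.
\end{proof}

By compactness, if $I$ is admissible, then for every $\lambda\in I\setminus\{0\}$ inequality \eqref{mourre} holds with a real function
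\begin{equation}\label{X}
X(\xi)=\sum_{m\in\lambda\Z^d,\ |m|\le K_0}X_me^{im\cdot\xi},\qquad\sum_m|X_m|\le C,
\end{equation}
where $K_0$ and all constants are independent of $\lambda$.

\section{Estimates in $\R^d$}

In this section $I$ is admissible, $\lambda\in I\setminus\{0\}$, $\omega\ge\omega_0$, and
\[
\cP=b(D)-a^\lambda.
\]
The substitution $y=\omega x$ turns $b(D)-\omega a^\eps$ into $\omega\cP$ with $\lambda=\eps\omega$. We consider compactly supported $U\in L_2(\R^d;\C^N)$ with $\cP U\in L_2(\R^d;\C^N)$. The Bloch transform
\[
\widehat U(\zeta)(x)=c_\lambda\sum_{m\in\Z^d}e^{-i\lambda\zeta\cdot(x+m)}U(\lambda(x+m))
\]
is an entire $\mathcal D$-valued function of $\zeta$, and $\widehat{\cP U}(\zeta)=S(\zeta,\lambda)\widehat U(\zeta)$. With a suitable $c_\lambda>0$,
\begin{equation}\label{planch}
\int_{\mathcal B_\lambda}\|\widehat U(\xi+\zeta)\|^2d\xi=\|e^{y\cdot\Im\zeta}U\|^2,\qquad\zeta\in\C^d.
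\end{equation}

\subsection{Fields supported in a half-space}

\begin{proposition}\label{half}
Let $t(y)=e\cdot(y-y_0)$, where $|e|=1$, and let $0<\delta\le1$. If $U$ is supported in $\{t\ge0\}$, then
$\|e^{-\delta t}U\|\le C_\delta\|\cP U\|$.
\end{proposition}

\begin{proof}
Let $V(\zeta)=e^{i\zeta\cdot y_0}\widehat U(\zeta)$ and $W(\zeta)=e^{i\zeta\cdot y_0}\widehat{\cP U}(\zeta)$. The value $V(\xi-i\delta e)$ is the mean of $V(\xi+(z-i\delta)e)$ over any circle $|z|=r$. By Lemma \ref{circ},
\[
\|V(\xi-i\delta e)\|^2\le C\sum_{r\in\mathcal R}\int_0^{2\pi}\|W(\xi+(re^{i\theta}-i\delta)e)\|^2d\theta.
\]
Integrate over $\mathcal B_\lambda$ and use \eqref{planch}. On the left we get $\|e^{-\delta t}U\|^2$. On the right we get the quantities $\|e^{(r\sin\theta-\delta)t}\cP U\|^2$. They do not exceed $\|\cP U\|^2$, because $r\le\delta$ and $t\ge0$ on the support.
\end{proof}

\subsection{The boundary layer}

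\begin{proposition}\label{layer}
Let $U$ vanish outside $\Omega\cup\Sigma_1$. Then for $K\ge1$ and $0<\delta\le1$,
\[
\|U\|_{L_2(\Sigma_K)}\le C_\delta e^{\delta K}\big(\|\cP U\|+\omega^{-1/2}\|U\|\big).
\]
\end{proposition}

\begin{proof}
It suffices to prove this for each of the $C^{1,1}$ domains in Condition \ref{dom}. So let $\partial\O\in C^{1,1}$. For $y'\in\partial\Omega$ we then have
\begin{equation}\label{curv}
n(y')\cdot(y-y')\le\frac{C|y-y'|^2}{\omega}\quad(y\in\overline\Omega),\qquad |n(y')\cdot(y-y')|\le\frac{C|y-y'|^2}{\omega}\quad(y\in\partial\Omega).
\end{equation}
Put $\ell=\omega^{1/2}$. If $K\ge\ell$, the claim is trivial, since $e^{\delta K}\ge\delta\ell$. Let $K<\ell$, and let $\{y_j\}$ be a maximal $\ell$-separated subset of $\partial\Omega$. The balls $B(y_j,2\ell)$ cover $\Sigma_K$. Choose $\chi_j\in C_0^\infty(B(y_j,3\ell))$ equal to $1$ on $B(y_j,2\ell)$, with $|\nabla\chi_j|\le C/\ell$.

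Put $t_j(y)=C_0-n(y_j)\cdot(y-y_j)$. If $C_0$ is a large constant, \eqref{curv} shows that $t_j\ge0$ on the support of $\chi_jU$, and $t_j\le K+2C_0$ on $\Sigma_K\cap B(y_j,2\ell)$. By Proposition \ref{half},
\[
\|U\|_{L_2(\Sigma_K\cap B(y_j,2\ell))}\le C_\delta e^{\delta K}\big(\|\cP U\|_{L_2(B(y_j,3\ell))}+\ell^{-1}\|U\|_{L_2(B(y_j,3\ell))}\big).
\]
Square and sum over $j$, using the bounded overlap of the balls.
\end{proof}

\subsection{The basic inequality}

\begin{theorem}\label{basic}
Let $U$ vanish outside $\Omega\cup\Sigma_1$, and let $\cP U=F+G$, where $F,G\in L_2$ and $G$ vanishes outside $\Sigma_1$. Then
\[
\omega^{-1/2}\|U\|+\|U\|_{L_2(\Sigma_1)}\le C\big(\omega^{1/2}\|F\|+\|G\|\big).
\]
\end{theorem}

\begin{proof}
Take $X$ from \eqref{X}. The operators $X_j(D)$ are selfadjoint combinations of translations by periods of $a^\lambda$, so they commute with $\cP$. Put
\[
\cA=\tfrac12\sum_j\big(y_jX_j(D)+X_j(D)y_j\big).
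\]
Since $i[\cP,y_j]=b_j$, we have $i[\cP,\cA]=\sum_jb_jX_j(D)$. The Bloch transform turns this operator into multiplication by $b(X(\xi))$. Integrating \eqref{mourre} over $\mathcal B_\lambda$, we get
\[
\|U\|^2\le2|(\cP U,\cA U)|+C\|\cP U\|^2.
\]
The translations in $\cA$ have length at most $K_0$, and $|y|\le C\omega$ on the supports involved. Therefore
\[
\|U\|^2\le C\omega\big(\|F\|\|U\|+\|G\|\|U\|_{L_2(\Sigma_{K_0+1})}\big)+C\|F+G\|^2.
\]
Denote $\alpha=\omega^{-1/2}\|U\|$ and $\gamma=\omega^{1/2}\|F\|+\|G\|$. By Proposition \ref{layer}, $\|U\|_{L_2(\Sigma_{K_0+1})}\le C(\alpha+\gamma)$. Hence $\alpha^2\le C\gamma(\alpha+\gamma)$, which gives $\alpha\le C\gamma$ and then the bound in the layer.
\end{proof}

\section{The stationary problems}

We pass to $y=\omega x$, put $\lambda=\eps\omega$, and extend all functions by zero outside $\Omega$. The boundary values then become surface sources, which we have to replace by sources in $L_2$.

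\subsection{Second order systems}\label{sec51}
Let $L=\beta(D)^*g^\lambda\beta(D)-\rho^\lambda$, $u\in H_0^1(\Omega)$, and $Lu=F\in L_2$ in $\Omega$. In $\R^d$ we have
\[
Lu=F+q,\qquad q=\partial_\nu u\,dS\in H^{-1}(\R^d).
\]
Let $w=(\beta(D)^*\beta(D)+1)^{-1}q$, so that $\|w\|_{H^1}\le C\|q\|_{H^{-1}}$. Let $\chi\in C_0^\infty(\Sigma_1)$ equal $1$ on $\Sigma_{1/2}$, with $|\nabla\chi|\le C$. Then
\[
q=\chi q=\beta(D)^*W+G_0,\qquad W=\chi\beta(D)w,\quad G_0=\chi w-[\beta(D)^*,\chi]\beta(D)w.
\]
The field $U=(u,\,g^\lambda\beta(D)u-W)$ satisfies $\cP U=(F,0)+(G_0,(g^\lambda)^{-1}W)$. Also $\|\nabla u\|\le C\|\beta(D)u\|$. Theorem \ref{basic} gives
\[
\omega^{-1/2}\|u\|_{H^1}\le C\big(\omega^{1/2}\|F\|+\|q\|_{H^{-1}}\big).
\]
By \eqref{trace}, this implies \eqref{secest} after returning to the variable $x$. We also record the consequence of Proposition \ref{layer}:
\begin{equation}\label{Z}
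\begin{gathered}
\|u\|_{L_2(\Sigma_K)}+\|\beta(D)u\|_{L_2(\Sigma_K)}\le C_\delta e^{\delta K}\cZ,\\
\cZ:=\|q\|_{H^{-1}}+\omega^{1/2}\|F\|+\omega^{-1/2}\|u\|.
\end{gathered}
\end{equation}

\subsection{Maxwell fields near the boundary}
Let $\cP U=F=(F_1,F_2)$ in $\Omega$, and let $J=\|n\times U\|_{L_2(\partial\Omega)}<\infty$. The difficulty here is that surface currents in $L_2$ do not control surface charges. The next lemma is used to absorb them.

\begin{lemma}\label{conc}
There is $\kappa>0$ such that for $0<r\le r_1$,
\[
\|U\|_{L_2(\Sigma_r)}\le Cr^\kappa\|U\|_{L_2(\Sigma_1)}+C(\|F\|+J).
\]
\end{lemma}

\begin{proof}
Fix a chart $\cC$. Let $E$ be the sum of the $L_2$-norms of $U$ and $F$ on $3\cC$ and of $n\times U$ on $\partial\Omega\cap3\cC$. Take $\chi\in C_0^\infty(3\cC)$ equal to $1$ on $2\cC$. By the equation and \eqref{trace}, $\|\curl(\chi u)\|_{H^{-3/4}(\R^3)}\le CE$. So the Helmholtz decomposition in $\R^3$ gives
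\[
\chi u=\nabla\phi+z,\qquad\|z\|_{L_{12/5}}\le C\|z\|_{H^{1/4}}\le CE.
\]
In $2\cC\setminus\overline\Omega$ we have $\nabla\phi=-z$. Let $\phi_1$ be the even reflection of $\phi$ from this set across the graph. Then in $\Omega\cap2\cC$,
\[
u=\nabla(\phi-\phi_1)+z_1,\qquad z_1=z+\nabla\phi_1,\qquad\|z_1\|_{L_{12/5}}\le CE,
\]
and $\phi-\phi_1$ vanishes on $\partial\Omega\cap2\cC$.

The equation implies $\div(\eta^\lambda u+F_1)=0$ in $\Omega$. Let $\phi_2\in H_0^1(\Omega\cap2\cC)$ solve $\div(\eta^\lambda\nabla\phi_2+F_1)=0$; then $\|\nabla\phi_2\|\le C\|F\|_{L_2(3\cC)}$. Applying (K1) to $\phi-\phi_1-\phi_2$ with $f_1=-\eta^\lambda z_1$, we find that $\|u-\nabla\phi_2\|_{L_{2+\sigma}(\Omega\cap\cC)}\le CE$. By H\"older's inequality,
\[
\|u\|_{L_2(\Sigma_r\cap\cC)}\le Cr^\kappa E+C\|F\|_{L_2(3\cC)},\qquad\kappa=\tfrac12-\tfrac1{2+\sigma}.
\]
The same argument applies to $v$. Square and sum over the charts.
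\end{proof}

\subsection{Proof of Theorem \ref{main}}
Below, $\div$ and $\nabla\div$ act on each of the two three-dimensional components. In $\R^3$,
\begin{equation}\label{ext}
\cP U=F+\mathcal J,\qquad\mathcal J=ib(n)U\,dS,\qquad\div\mathcal J=-\div(a^\lambda U+F),
\end{equation}
and $\|\mathcal J\|_{H^{-1}}\le CJ$. Let $\chi\in C_0^\infty(B(0,1))$ equal $1$ near $0$, let $r\le r_1/2$, and put $E_r(y)=\chi(y/r)/(4\pi|y|)$. Then $-\Delta E_r=\delta_0-\varphi_r$, where $\varphi_r=r^{-3}\varphi_1(\cdot/r)\in C_0^\infty(B(0,r))$. Since $-\Delta=b(D)^2-\nabla\div$, we have
\[
\mathcal J=b(D)W+\varphi_r*\mathcal J-\nabla\div E_r*\mathcal J,\qquad W:=b(D)E_r*\mathcal J.
\]
Consequently,
\[
\cP(U-W)=F+G,\qquad G=a^\lambda W+\varphi_r*\mathcal J-\nabla\div E_r*\mathcal J.
\]
The function $W$ and all three terms of $G$ are supported in $\Sigma_r$. Convolution with $E_r$ gains two derivatives, so $\|W\|+\|\varphi_r*\mathcal J\|\le C_rJ$.

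By \eqref{ext}, the last term of $G$ equals $\nabla\div E_r*(a^\lambda U+F)$. The symbol of this convolution has norm $|1-\int e^{-ir\xi\cdot y}\varphi_1(y)\,dy|$, which is bounded uniformly in $r$. The values of the convolution in $\Sigma_r$ depend only on the values of $a^\lambda U+F$ in $\Sigma_{2r}$. Thus
\[
\|G\|\le C_rJ+C\|U\|_{L_2(\Sigma_{2r})}+C\|F\|.
\]
Theorem \ref{basic} for $U-W$ and Lemma \ref{conc} now give
\[
\omega^{-1/2}\|U\|+\|U\|_{L_2(\Sigma_1)}\le C\omega^{1/2}\|F\|+C_rJ+Cr^\kappa\|U\|_{L_2(\Sigma_1)}.
\]
Fix $r$ so small that the last term is absorbed. Then $\|U\|\le C(\omega\|F\|+\omega^{1/2}J)$, which is \eqref{mainest} in the variable $x$. \qed

\begin{proof}[Proof of Corollary \ref{imp}]
Green's formula holds for fields with tangential traces in $L_2$, since smooth fields are dense among them \cite[Chapter 3]{Mo}. With $f=(b(D)-\omega a^\eps)U$ it gives $\vartheta\|n\times v\|^2_{L_2(\partial\O)}=-\Im(f,U)$. So $\|n\times U\|^2_{L_2(\partial\O)}\le C_\vartheta\|f\|\|U\|$. Substitute this in \eqref{mainest}.
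\end{proof}

\section{The study of the acoustics operator}

We use the assumptions and coordinates of Subsection \ref{ac}. The lattice has changed, but \eqref{Z} is still valid for small $\lambda$, since $\delta$ there is arbitrary. Our aim is the stationary form of Theorem \ref{gcc}.

\begin{proposition}\label{stat}
Let $\Gamma$ satisfy the geometric control condition. There is $\lambda_2>0$ such that for $\omega_0\le\omega\le\lambda_2/\eps$, $u\in H_0^1(\O)$ and $f=(A_\eps-\omega^2\rho^\eps)u\in L_2(\O)$,
\begin{equation}\label{low}
\omega\|u\|+\|\nabla u\|\le C\big(\|f\|+\|\partial_\nu u\|_{L_2(\Gamma)}\big).
\end{equation}
If $g$ is H\"older continuous, then also
\begin{equation}\label{up}
\|\nabla u\|_{L_2(\partial\O)}\le C\big(\|f\|+\omega\|u\|\big).
\end{equation}
\end{proposition}

\subsection{The escape function}

\begin{lemma}\label{esc}
There is a real function $p(x,\xi)=\sum_mp_m(x)e^{im\cdot\xi}$, with finitely many $m\in\R^d$ and $p_m\in C_0^\infty(\R^d)$, such that
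\begin{align}
\xi\cdot\nabla_xp&>0\quad\text{on }\cK_1=\overline\O\times\{|\xi|=1\},\label{p1}\\
n(x)\cdot\nabla_\xi p&<0\quad\text{on }\cK_2=(\partial\O\setminus\Gamma)\times\{|\xi|\le1\}.\label{p2}
\end{align}
\end{lemma}

\begin{proof}
Write $z=(x,\xi)$, $h_1(z)=(\xi,0)$ and $h_2(z)=(0,-n(x))$. A $\delta$-chain is a finite polygonal path, each closed segment of which lies in an open ball $B(z',\delta)$ with $z'\in\cK_l$, $l=1$ or $2$, and has direction $h_l(z')$. We claim that for some $\delta>0$ the lengths of $\delta$-chains are bounded.

Otherwise take chains with $\delta\to0$, parametrized by arc length $s$ on intervals exhausting $\R$. Along a subsequence they converge locally uniformly to a curve $z(s)$, and the indicators of the segments with $l=1$ converge weakly to a function $\alpha(s)\in[0,1]$. Almost everywhere,
\[
x'=\alpha\xi,\qquad\xi'=-(1-\alpha)n(x),\qquad z\in\cK_1\text{ if }\alpha>0,\qquad z\in\cK_2\text{ if }\alpha<1.
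\]
The function $t(s)=\int_0^s\alpha$ is unbounded in both directions. Indeed, otherwise $x(s)$ would converge to a point of $\partial\O$, and $\xi(s)$ would be unbounded. As a function of $t$, the curve $x$ has $\dot x=\xi$ and $|\dot x|=1$ a.e. It is a ray, with $\mathfrak m$ the image of $(1-\alpha)ds$. On the support of $\mathfrak m$ we have $x\notin\Gamma$, a contradiction.

Fix such a $\delta$, and let $p_*(z)$ be the supremum of the lengths of $\delta$-chains ending at $z$ (zero if there are none). This function is bounded and lower semicontinuous. By appending a segment we see that
\[
p_*(z+sh_l(z'))\ge p_*(z)+s\qquad\text{for }z'\in\cK_l,\ |z-z'|<\delta/2,\ 0<s<\delta/2.
\]
Hence the mollification $p$ of $p_*$ at scale $\delta/2$ satisfies $h_l\cdot\nabla p\ge1$ on $\cK_l$. Finally, cut $p$ off outside a large cube and take a long symmetric partial sum of its Fourier series in $\xi$.
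\end{proof}

\subsection{The identity}
We pass to $y=\omega x$ and use the notation $F,q,\cZ$ of Subsection \ref{sec51}. Note that $\|u\|_{H^1}\le C(\|u\|+\|F\|)$. For each $m$, let $m_\lambda$ be a period of $g^\lambda$ and $\rho^\lambda$ with $|m_\lambda-m|\le C\lambda$ and $(-m)_\lambda=-m_\lambda$. Let $M$ be an upper bound for all $|m|$ and $|m_\lambda|$. Put
\[
(\cA u)(y)=\sum_mp_m\Big(\frac{y+m_\lambda/2}{\omega}\Big)u(y+m_\lambda),
\]
and define $\cA'$ in the same way from $\nabla p_m$. Since $p_{-m}=\overline{p_m}$, the operator $\cA$ is selfadjoint. It commutes with $g^\lambda$ and $\rho^\lambda$, and $\nabla\cA u=\cA\nabla u+\omega^{-1}\cA'u$. Testing $Lu=F+q$ with $\cA u$ and taking imaginary parts, we get
\begin{equation}\label{id}
\omega^{-1}\Im(g^\lambda\nabla u,\cA'u)=\Im(F,\cA u)+\Im(q,\cA u).
\end{equation}
This identity is exact. Each of its terms can now be homogenized on a ball of bounded size, where no phase error accumulates.

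\subsection{Local passage to the limit}\label{loc}
Let $B=B(y_0,R)$ with $R$ fixed. Assume that $2B\subset\Omega$ or that $y_0\in\partial\Omega$. Let $\chi\in C_0^\infty(B)$ be real, with $|\nabla^l\chi|\le CR^{-l}$ for $l\le3$. Consider a sequence of such data with $\lambda\to0$, $\omega\to\infty$, $\|u\|_{H^1(2B)}=1$ and $\|F\|_{L_2(2B)}\to0$. Move $y_0$ to the origin. Along a subsequence, $y_0/\omega\to x_0$, the functions $\chi$ converge in $C^2$, and $u\rightharpoonup w$ in $H^1(2B)$.

In the interior case, (K2) gives $g^\lambda\nabla u\rightharpoonup\nabla w$ and $\Delta w+w=0$. In the boundary case the same holds in the half-ball $\{t>0\}$, $t=-n(x_0)\cdot y$, and $w=0$ for $t\le0$. In this case, moreover,
\begin{equation}\label{strong}
\chi q\to-\chi\,\partial_tw\,dS|_{t=0}\quad\text{strongly in }H^{-1}.
\end{equation}
To see this, let $\phi\rightharpoonup\phi_0$ in $H^1$. By (K1) and its interior version, the products $g^\lambda\nabla u\cdot\nabla(\chi\overline\phi)$ are bounded in $L_s$ for some $s>1$. By (K2), their weak limit is $\nabla w\cdot\nabla(\chi\overline{\phi_0})$. So $(\chi q,\phi)$ tends to the pairing of the claimed limit with $\phi_0$. As the weakly convergent sequence $\phi$ is arbitrary, \eqref{strong} follows.

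We use this in the following way. Let $\mathcal Q(u)$ be a real linear combination of
\[
\|\chi u\|^2,\qquad\|\chi q\|^2_{H^{-1}},\qquad\Im(\chi g^\lambda\nabla u,\cA'\chi u),\qquad\Im(\chi q,\cA\chi u),
\]
minus a nonnegative multiple of the squared $H^1$-norm of $u$ on $B$ or on $B\cap\Sigma_K$. Along the sequences above, the four terms converge and the last norm is lower semicontinuous. Suppose that the limit expression is nonpositive for every possible $w$. Then, for each $\theta>0$,
\begin{equation}\label{transfer}
\mathcal Q(u)\le\theta\|u\|^2_{H^1(2B)}+C_{\theta}\|F\|^2_{L_2(2B)}
\end{equation}
if $\lambda$ is small and $\omega$ is large. The constant and these restrictions depend on $\theta$, $R$ and $\mathcal Q$. Indeed, otherwise there are normalized counterexamples with $\lambda\to0$, $\omega\to\infty$ and $C_\theta\to\infty$. Since $\mathcal Q(u)\le C(1+\|F\|^2_{L_2(2B)})$, they have $F\to0$, and the limit expression is at least $\theta$.

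\subsection{The interior term}

\begin{lemma}\label{int}
If \eqref{p1} holds, then $\Im(g^\lambda\nabla u,\cA'u)\ge c\|u\|^2-C\cZ^2$ for small $\lambda$ and large $\omega$.
\end{lemma}

\begin{proof}
By \eqref{p1}, $\xi\cdot\nabla_xp\ge2c-C(1-|\xi|^2)^2$ on $\overline\O\times\R^d$. For an interior limit $w$ we have $\|(\Delta+1)(\chi w)\|\le CR^{-1}\|w\|_{H^1(B)}$. By Plancherel's theorem,
\[
\Im(\chi\nabla w,(\nabla_xp)(x_0,D)\chi w)\ge2c\|\chi w\|^2-CR^{-1}\|w\|^2_{H^1(B)}.
\]
Take a partition $\sum\chi_j^2=1$ of $\R^d$ at scale $R$. Since $\sum_j\chi_j(y)\chi_j(y+m_\lambda)=1+O(R^{-1})$, the sum of the terms $\Im(\chi_jg^\lambda\nabla u,\cA'\chi_ju)$ differs from $\Im(g^\lambda\nabla u,\cA'u)$ by $O(R^{-1})\|u\|_{H^1}^2$. Apply \eqref{transfer} with $\theta=1/R$ to the balls with $2B_j\subset\Omega$. The other balls meeting $\Omega$ lie in $\Sigma_{4R}$, so by \eqref{Z} they contribute at most $C_R\cZ^2$. Thus
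\[
\Im(g^\lambda\nabla u,\cA'u)\ge2c\|u\|^2-CR^{-1}\|u\|^2_{H^1}-C_R\cZ^2.
\]
It remains to fix a large $R$.
\end{proof}

\subsection{The boundary term}

\begin{lemma}\label{bdy}
Let \eqref{p2} hold, where now $\Gamma$ is any open subset of $\partial\O$, possibly empty. There is $c>0$ such that for every $\theta>0$,
\[
\Im(q,\cA u)\le-c\|q\|^2_{H^{-1}}+C_\theta\|\partial_\nu u\|^2_{L_2(\omega\Gamma)}+\theta\cZ^2,
\]
provided that $\lambda$ is small and $\omega$ is large, depending on $\theta$.
\end{lemma}

\begin{proof}
\textbf{The boundary symbol.} For $x\in\partial\O$ and $\xi'\perp n=n(x)$, put $\varkappa^2=1-|\xi'|^2$, $t_m=-n\cdot m$, and
\[
p^\partial(x,\xi')=\Im\sum_{t_m>0}p_m(x)e^{im\cdot\xi'}\,\frac{\sin\varkappa t_m}{\varkappa}.
\]
This function is continuous. For $|\xi'|<1$ the relation $p_{-m}=\overline{p_m}$ gives
\[
p^\partial(x,\xi')=\frac{p(x,\xi'+\varkappa n)-p(x,\xi'-\varkappa n)}{4\varkappa}.
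\]
By \eqref{p2} and compactness, there are $c,\gamma\in(0,1)$ and a closed neighborhood $\mathcal V$ of $\partial\O\setminus\Gamma$ in $\partial\O$ such that $p^\partial\le-2c$ for $x\in\mathcal V$ and $|\xi'|^2\le1+\gamma^2$.

\textbf{The half-space.} Let $w$ be a boundary limit with $x_0\in\mathcal V$. Let $K\ge2M+2$ and $R\ge4K$. Denote by $\|w\|_K$ the $H^1$-norm of $w$ on $B\cap\{0<t<K\}$. Let $\phi(\xi',t)$ and $h(\xi',t)$ be the tangential Fourier transforms of $\chi w$ and $(\Delta+1)(\chi w)$ for $t>0$. Then
\[
\phi''+\varkappa^2\phi=h,\quad\phi(0)=0,\qquad\int\big(R^2\|h\|^2_{L_2(0,K)}+|\phi(K)|^2\big)d\xi'\le C\|w\|_K^2.
\]
By \eqref{strong}, the limit of $\Im(\chi q,\cA\chi u)$ is $\int\Theta\,d\xi'$, where
\[
\Theta(\xi')=\Im\Big(\overline{\phi'(0)}\sum_{t_m>0}p_m(x_0)e^{im\cdot\xi'}\phi(t_m)\Big).
\]
If $|\xi'|^2\le1+\gamma^2$, then $\phi(t)=\phi'(0)\varkappa^{-1}\sin\varkappa t+O(\|h\|_{L_2(0,K)})$ for $t\le M$. Hence
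\[
\Theta+c|\phi'(0)|^2\le C\|h\|^2_{L_2(0,K)}.
\]
Otherwise $\varkappa=is$ with $s\ge\gamma$. Then $\phi(t)-\phi(K)\sinh st/\sinh sK$ solves the Dirichlet problem on $(0,K)$ with right-hand side $h$. The Green function satisfies $|\mathcal G(t,t')|\le e^{-s|t-t'|}/2s$ and $|\partial_t\mathcal G(0,t')|\le e^{-st'}$. So in this case
\[
|\phi'(0)|^2+\max_{t\le M}|\phi(t)|^2\le C\big(e^{-\gamma K}|\phi(K)|^2+\|h\|^2_{L_2(0,K)}\big).
\]
Combining the two cases, we obtain, with $C$ independent of $K$ and $R$,
\begin{equation}\label{hs}
\int\Theta\,d\xi'+c\|\chi\partial_tw\|^2_{L_2(\{t=0\})}\le C(e^{-\gamma K}+R^{-2})\|w\|_K^2.
\end{equation}
The $L_2$-norm on the left dominates the $H^{-1}$-norm of the limit in \eqref{strong}.

\textbf{Summation.} Take functions $\chi_j$ supported in balls $B(y_j,R)$, $y_j\in\partial\Omega$, whose doubles have bounded overlap, such that $\sum\chi_j^2=1$ on $\Sigma_{R/4}$. Then $\|q\|^2_{H^{-1}}\le C\sum\|\chi_jq\|^2_{H^{-1}}$, and
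\[
\Big|(q,\cA u)-\sum_j(\chi_jq,\cA\chi_ju)\Big|\le CR^{-1}\|q\|_{H^{-1}}\|u\|_{H^1(\Sigma_{M+1})}\le CR^{-1}\cZ^2.
\]
It remains to bound the sum of $\Im(\chi_jq,\cA\chi_ju)+c\|\chi_jq\|^2_{H^{-1}}$.

If $y_j/\omega\notin\mathcal V$ and $\omega$ is large, then $\partial\Omega\cap B(y_j,R)\subset\omega\Gamma$. By \eqref{trace} and \eqref{Z}, these indices contribute at most $C\|\partial_\nu u\|_{L_2(\omega\Gamma)}\big(\cZ+\|\partial_\nu u\|_{L_2(\omega\Gamma)}\big)$. By \eqref{hs} and \eqref{transfer}, for any $\theta'>0$ the other indices contribute at most
\[
C(e^{-\gamma K}+R^{-2})\|u\|^2_{H^1(\Sigma_K)}+C\theta'\|u\|^2_{H^1(\Sigma_{2R})}+C_{\theta',R}\|F\|^2.
\]
By \eqref{Z} with $\delta=\gamma/4$, this does not exceed
\[
\big(Ce^{-\gamma K/2}+Ce^{\gamma K/2}R^{-2}+C_R\theta'+C_{\theta',R}\,\omega^{-1}\big)\cZ^2.
\]
Choose $K$, then $R$, then $\theta'$, and finally the bounds for $\lambda$ and $\omega$.
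\end{proof}

\subsection{Proof of Proposition \ref{stat}}
Take $p$ from Lemma \ref{esc}. By \eqref{id} and Lemmas \ref{int} and \ref{bdy},
\[
c\,\omega^{-1}\|u\|^2+c\|q\|^2_{H^{-1}}\le C\|F\|\|u\|+C_\theta\|\partial_\nu u\|^2_{L_2(\omega\Gamma)}+(\theta+C\omega^{-1})\cZ^2.
\]
Fix a small $\theta$. For small $\lambda$ and $\omega\ge\omega_1$, with $\omega_1$ large, we get $\cZ\le C(\omega^{1/2}\|F\|+\|\partial_\nu u\|_{L_2(\omega\Gamma)})$. This gives \eqref{low}.

Suppose that \eqref{low} fails in the range $\omega_0\le\omega\le\omega_1$, however small $\lambda_2$ is. Then, in the variable $x$, there is a sequence with $\eps\to0$, $\|u\|=1$, $f\to0$ and $\|\partial_\nu u\|_{L_2(\Gamma)}\to0$. By (K2), a subsequence converges in $L_2$ to a normalized Dirichlet eigenfunction of the Laplacian whose normal derivative vanishes on $\Gamma$. Its extension by zero is analytic near $\Gamma$, so it vanishes identically. This contradiction proves \eqref{low}.

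To prove \eqref{up}, let $Y$ be a smooth compactly supported field with $Y\cdot n>0$ on $\partial\O$. For small $r>0$, the function $p=-\sum_jY_j(x)\sin r\xi_j$ satisfies \eqref{p2} with $\Gamma=\emptyset$. By \eqref{id} and Lemma \ref{bdy},
\[
c\|q\|^2_{H^{-1}}\le C\omega^{-1}\|u\|^2_{H^1}+C\|F\|\|u\|+\theta\cZ^2.
\]
Together with \eqref{Z}, this yields
\begin{equation}\label{lay}
\|u\|_{H^1(\Sigma_1)}\le C\big(\omega^{1/2}\|F\|+\omega^{-1/2}\|u\|\big)
\end{equation}
for small $\lambda$ and large $\omega$. For bounded $\omega$, \eqref{lay} is the energy estimate.

Near each point of $\partial\Omega$, take a $C^{1,1}$ subdomain $G\subset\Omega\cap\Sigma_1$ of fixed size and character that coincides with $\Omega$ in a ball of fixed radius about that point. In $G$, write $u$ as the sum of the $H_0^1(G)$-solution of $-\div g^\lambda\nabla w=\rho^\lambda u+F$ and a solution of the homogeneous equation. Applying the two parts of (K3) and summing over a cover, we get
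\[
\|\nabla u\|_{L_2(\partial\Omega)}\le C\big(\|u\|_{H^1(\Sigma_1)}+\|F\|\big).
\]
With \eqref{lay}, this gives \eqref{up}. \qed

\section{The nonstationary problems}

\subsection{Proof of Theorem \ref{obs}}
The kernel of $\M_\eps$ does not depend on the coefficients. The distance from $U\in\operatorname{Dom}\M_\eps$ to it is at most $C\|b(D)U\|$, as the case $a=1$ shows. Hence, with a suitable $\omega_0>0$, all nonzero eigenvalues satisfy $|\omega|\ge2\omega_0$. By Proposition \ref{thr}($2^\circ$), the closed $\gamma$-neighborhood $I'$ of $I$ in $[0,\infty)$ is admissible for some $\gamma>0$. We claim that
\begin{equation}\label{haut}
\|U\|\le C\big(\|(\M_\eps-\omega)U\|+\|n\times v\|_{L_2(\partial\O)}\big),\qquad U\in\fH_\eps(I),\ \omega\in\R.
\end{equation}
If $|\omega|\ge\omega_0$ and $\eps|\omega|\in I'$, this is Theorem \ref{main}; for $\omega<0$ we first replace $v$ by $-v$. Any other $\omega$ is at distance at least $\min(\omega_0,\gamma)$ from the spectrum of $\M_\eps$ in $\fH_\eps(I)$, and \eqref{haut} follows from the spectral theorem.

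Fix $0\ne\chi\in C_0^\infty(0,1)$ and let $U(t)=e^{-it\M_\eps}U^0$. Apply \eqref{haut} to $\int e^{i\omega t}\chi(t/T)U(t)\,dt$, square, and integrate in $\omega$. By Plancherel's theorem and conservation of energy,
\[
T\|U^0\|^2\le CT^{-1}\|U^0\|^2+C\int_0^T\|n\times v\|^2_{L_2(\partial\O)}dt.
\]
For large $T$ this proves $1^\circ$.

To prove $2^\circ$, let $U$ be the controlled solution; it is constructed by subtracting $(\psi,0)$ and using Duhamel's formula. Let $U'(t)=(u',v')$ be a free solution in $\fH_\eps(I)$. Green's formula gives
\[
(a^\eps U(T),U'(T))=(a^\eps U^0,U'(0))-\int_0^T\!\!\int_{\partial\O}(n\times\psi)\cdot\overline{v'}\,dS\,dt,
\]
where the boundary integral is a duality pairing. Write the double integral as $(a^\eps\mathcal L\psi,U'(0))$ with $\mathcal L\psi\in\fH_\eps(I)$. The set $\{\mathcal L\psi:\|n\times\psi\|_{L_2}\le1\}$ is convex and balanced. Its support function at $U'(0)$ is $\|n\times v'\|_{L_2((0,T)\times\partial\O)}$, which is at least $c\|U'(0)\|$ by $1^\circ$. As $\fH_\eps(I)$ is finite-dimensional, the set contains a ball about $0$ of radius independent of $\eps$. So we can choose $\psi$ of the required size such that $\mathcal L\psi$ is the projection of $U^0$ onto $\fH_\eps(I)$. \qed

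\subsection{Completion of the proofs of Theorems \ref{second} and \ref{gcc}}
The Dirichlet eigenfrequencies satisfy $\omega_j\ge2\omega_0$ for a suitable $\omega_0$. As above, \eqref{secest} extends to all real $\omega$ for $u\in\fH_\eps^D(I)$, with $|\omega|$ on the left. Indeed, for the remaining values of $\omega$ we have $|\omega_j^2-\omega^2|\ge c(\omega_j+|\omega|)$. The same applies to \eqref{low} with $I=[0,\lambda_0]$, $\lambda_0=\lambda_2/2$. For a wave $u$ and $\chi_T=\chi(\cdot/T)$,
\[
(\rho^\eps\partial_t^2+A_\eps)(\chi_Tu)=\rho^\eps(2\chi_T'u_t+\chi_T''u).
\]
For large $T$, Plancherel's theorem gives
\[
T\mathcal E(u)\le CT^{-1}\mathcal E(u)+C\int_0^T\|\partial_\nu u\|^2dt,
\]
with the last norm taken over $\partial\O$ or $\Gamma$, respectively. This proves both observability estimates.

For the reverse inequality, apply \eqref{up} at the point of $[\omega_0,\lambda_2/\eps]$ nearest to $|\omega|$. This interval is nonempty unless $\fH^D_\eps(I)=\{0\}$. For $u\in\fH_\eps^D(I)$ and all real $\omega$ we obtain
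\[
\|\nabla u\|_{L_2(\partial\O)}\le C\big(\|(A_\eps-\omega^2\rho^\eps)u\|+(1+|\omega|)\|u\|\big).
\]
Now use Plancherel's theorem with a cut-off function equal to $1$ on $[0,T]$. The bounds for eigenfunctions are \eqref{low} and \eqref{up} with $f=0$. \qed

\section{Thresholds. Sharpness of the results}

\subsection{Proof of Proposition \ref{thr}}
$1^\circ$. By Lemma \ref{mult}($2^\circ$), there are no thresholds in $(0,\lambda_1]$. A linear space of Hermitian forms contains no positive definite form exactly when it is annihilated by a nonzero nonnegative matrix. So $(k,\lambda)$ gives a threshold exactly when there are $V_1,\dots,V_r\in\cN(k,\lambda)$, not all zero, such that
\begin{equation}\label{flux}
\sum_l(b_jV_l,V_l)=0,\qquad j=1,\dots,d.
\end{equation}
Here $r$ is any integer with $r\ge\dim\cN(k,\lambda)$.

Near a point $(k',\lambda')$ with $\lambda'>0$, put $r=\dim\cN(k',\lambda')$. The Lyapunov--Schmidt reduction represents the kernel as $\{\mathcal W(k,\lambda)w:w\in\C^r,\ E(k,\lambda)w=0\}$, where $\mathcal W$ and the matrix $E$ are analytic and $\mathcal W$ is injective. The solutions $(k,\lambda,w_1,\dots,w_r)$ of \eqref{flux} with $\sum|w_l|^2=1$ thus form a real analytic set. Along a differentiable curve in this set, differentiate $\cH V_l=0$ and take the inner product with $V_l$. We get $\dot\lambda\,(aV_l,V_l)=(b(\dot k)V_l,V_l)$, so $\dot\lambda=0$ by \eqref{flux}. A real analytic set is locally connected by piecewise differentiable arcs \cite{Lo}. Hence $\lambda$ is locally constant on it. By compactness and periodicity in $k$, each compact subset of $(0,\infty)$ contains finitely many thresholds.

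$2^\circ$. If $\lambda_j\to\lambda>0$ and each $\Phi_{\lambda_j}$ contains a line, then by periodicity and compactness so does $\Phi_\lambda$. Together with $1^\circ$, this shows that the regular values form an open set.

For $k\notin2\pi\Z^d$, let $\Lambda(k)$ be the least positive eigenvalue of $a^{-1}b(D+k)$. Put $\Lambda=0$ on $2\pi\Z^d$. The substitution $W=aV$ shows that
\[
\Lambda(k)^{-1}=\max_{0\ne W\in\operatorname{Ran}b(D+k)}\frac{(b(D+k)^{-1}W,W)}{(a^{-1}W,W)},
\]
where the inverse is taken on the range. The signature of $b(\xi)$ is constant on the connected set $\R^d\setminus\{0\}$, and $b$ is odd, so $b(\xi)$ always has a positive eigenvalue. Hence $\Lambda(k)\asymp\dist(k,2\pi\Z^d)$. By perturbation theory, $\Lambda$ is continuous.

Suppose that $\lambda<\lambda_*$ and $\Phi_\lambda$ contains a line. Let $s_0$ be the infimum of those $s$ for which $\{\Lambda\le s\}$ has an unbounded connected subset. Then $0<s_0\le\lambda$, so $s_0$ is not a threshold. Take $Y$ from Lemma \ref{mult}($1^\circ$) with $\lambda'=s_0$. By first order perturbation theory, there is $\gamma\in(0,s_0)$ such that $\Lambda$ decreases along the flow of $-Y$ at a rate at least $c>0$ while $|\Lambda-s_0|\le\gamma$. In a fixed time the flow therefore maps $\{\Lambda\le s_0+\gamma\}$ into $\{\Lambda\le s_0-\gamma\}$. It moves points by a bounded distance, so it preserves unbounded connected sets. This contradicts the choice of $s_0$.

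$3^\circ$. We follow the argument of Thomas \cite{Th}. The closure of a line in a torus is a coset of a subtorus. So if $\Phi_\lambda$ contains a line, it contains a line $k+\R m$ with $0\ne m\in\Z^3$, and we may assume that $k\cdot m=\pi$. By the analytic Fredholm theorem, the Maxwell system has a nonzero Bloch solution $U=(u,v)$ with quasimomentum $k+i\tau m$ for every $\tau\in\R$.

Put $h=\nabla\log\eta$. Then $\div u=-h\cdot u$ and $|\curl u|+|\curl\curl u|\le C|U|$. Hence $|\Delta u+(h\cdot\nabla)u|\le C|U|$, and similarly for $v$. As in \cite{CP}, it follows that $W=(\eta^{1/2}u,\mu^{1/2}v)$ satisfies $|\Delta W|\le C|W|$. On the other hand, for $\zeta=k+i\tau m+2\pi l$ with $l\in\Z^3$, we have $|\Im\zeta\cdot\zeta|\ge2\pi|\tau|$. Expanding the periodic factor of $W$ in a Fourier series, we get a contradiction for large $\tau$. \qed

\subsection{Proof of Proposition \ref{sharp}}
Let $V$ span $\cN(k,\lambda)$, with $(b_jV,V)=0$ for all $j$. Then the equations $\cH(k,\lambda)V_j=-b_jV$ are solvable. For $0\ne\phi\in C_0^\infty(\O)$ and $\omega=\lambda/\eps$, put
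\[
U_\eps=e^{ik\cdot x/\eps}\Big(\phi V^\eps+\eps\sum_j(D_j\phi)V_j^\eps\Big).
\]
Then
\[
(b(D)-\omega a^\eps)U_\eps=\eps e^{ik\cdot x/\eps}\sum_{j,l}(D_lD_j\phi)\,b_lV_j^\eps,
\]
which is $O(\eps)$ in $L_2$. Since $\|U_\eps\|\asymp1$ and $U_\eps$ vanishes near $\partial\O$, the first claim follows.

Let $U^0$ be the projection of $U_\eps$ onto $\fH_\eps(I)$, and let $W(t)=e^{-it\M_\eps}U^0-e^{-it\omega}U_\eps$. The spectral theorem gives $\|W\|+\eps\|\M_\eps W\|\le C_T\eps$ on $[0,T]$. In particular, $\|U^0\|\asymp1$. Near $\partial\O$, the field $W$ equals $e^{-it\M_\eps}U^0$, so it satisfies the divergence conditions and the perfect conductivity conditions. Apply the local $H^1$-estimate for smooth coefficients \cite{We} and the trace theorem on balls of radius $\eps$. We get
\[
\|W\|^2_{L_2(\partial\O)}\le C\big(\eps^{-1}\|W\|^2+\eps\|\M_\eps W\|^2\big)\le C_T\eps.
\]
Hence \eqref{obsest} fails as $\eps\to0$. \qed

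\begin{remark}
Simple thresholds occur arbitrarily close to a homogeneous medium. Let $\mu=1$ and $\eta=\operatorname{diag}(1,1+s\cos2\pi x_1,1)$. For $s=0$ and $k=(\pi,0,0)$, the eigenvalue $\pi$ has multiplicity four. For small $s\ne0$, the electric fields $(0,\phi(x_1),0)$ give two simple eigenvalues $\pi(1\pm s/4)+O(s^2)$. For them $\phi$ can be taken real. The magnetic field is then imaginary, so the mean flux is zero. Thus the order $1/\eps$ of the cut-off cannot be improved in general.
\end{remark}

\end{document}
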